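\documentclass{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1:} (\emph{#2})}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\U}{\mathcal U}
\newcommand{\ee}{\mathfrak e}
\newcommand{\kk}{\mathfrak k}
\newcommand{\mass}{\mathsf m}
\newcommand{\ep}{\epsilon}
\newcommand{\se}{\sqrt{\epsilon}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Stable blow-up of Wave-Maps]{Stable blow-up of Wave-Maps in dimension $2+1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that finite time blow-up for energy critical wave maps $\Phi:\R^{2+1}\to\M$ can be stable in the energy space, with no symmetry assumption on the map or the target. If $\M$ has dimension at least three and contains a strictly stable minimal two-sphere, then an open and dense set of the data near this sphere leads to blow-up.
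\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\M\subset\R^N$ be a closed connected Riemannian manifold, isometrically embedded. A wave map is a function $\Phi:I\times\R^2\to\M$ such that
\begin{equation}\label{wm}
\Box\Phi\perp T_\Phi\M\ ,\qquad \Box=\partial_t^2-\Delta\ .
\end{equation}
The energy
\[
\E[\Phi]=\frac12\int_{\R^2}\big(|\partial_t\Phi|^2+|\nabla\Phi|^2\big)\,dx
\]
is conserved and scale invariant. We identify $\R^2\cup\{\infty\}$ with $\Sp$. The \emph{energy space} consists of the pairs $(\Phi_0,\Phi_1)\in H^1(\Sp;\M)\times L^2(\R^2)$ with $\Phi_1\in T_{\Phi_0}\M$. By the small data theory of Tao \cite{Tao} and Tataru \cite{Tat} and finite speed of propagation, such data have a maximal solution. On compact subintervals of its lifespan this solution depends continuously on the data, and it is smooth if the data are. We say that it \emph{blows up} if the lifespan has a finite endpoint.

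The threshold theorem of Sterbenz and Tataru \cite{ST1}, \cite{ST2} states that blow-up requires the concentration of a harmonic sphere. In particular it cannot happen below the least energy of such a sphere. The purpose of this article is to show what typical solutions do just above the energy of a stable harmonic sphere.

\subsection{The Question of Stability}

Blow-up solutions into the round sphere were constructed by Krieger, Schlag and Tataru \cite{KST}, Rodnianski and Sterbenz \cite{RS}, and Rapha\"el and Rodnianski \cite{RR}; see C\^arstea \cite{Ca} for surfaces of revolution. These solutions are equivariant. Those of \cite{RS} and \cite{RR} are stable within their symmetry class. Outside of symmetry, the closest result is that of Krieger, Miao and Schlag \cite{KMS}: certain solutions of limited smoothness from \cite{KST} persist under perturbations which are small in a norm stronger than the energy. (Stable self-similar blow-up without symmetry is known in the supercritical dimensions \cite{DM}.) To our knowledge it has remained open whether, for any compact target, the blow-up data in dimension $2+1$ contain an open subset of the energy space.

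We call a harmonic immersion $Q:\Sp\to\M$ \emph{strictly stable} if the Hessian of the Dirichlet energy at $Q$ is nonnegative, and vanishes only on the fields $dQ(X)$ with $X$ a conformal vector field. We fix such a map and write $\Sigma=Q(\Sp)$ and $E_Q=\frac12\int|\nabla Q|^2$. The main result is the following blow-up criterion.

\begin{thm}\label{main}
There are $\delta_0,\ep_0>0$ with the following property. Let $0<\ep\le\ep_0$, and let $(\Phi_0,\Phi_1)$ be finite energy data with
\begin{equation}\label{near}
\|\Phi_0-Q\|_{H^1(\Sp)}<\delta_0\ ,\qquad \E[\Phi]<E_Q+\ep\ .
\end{equation}
Suppose that for some $T\geq1$
\begin{equation}\label{far}
\frac1{\pi T^2}\int_{|x|<T}\dist(\Phi_0,\Sigma)\,dx>\ep^{1/3}\ .
\end{equation}
Then the solution blows up at a time in $(0,T]$, and also at a time in $[-T,0)$.
\end{thm}

The hypotheses are open conditions. Condition \eqref{far} is also cheap to arrange, since in two dimensions the value at infinity can be changed at almost no cost in energy. Let $\U$ be the neighborhood of $(Q,0)$ defined by \eqref{near} with $\ep=\ep_0$.

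\begin{cor}[Generic Blow-up]\label{dense}
Let $\dim\M\geq3$, and let $\ep_0$ be small enough. Then $\U$ contains an open and dense subset of data which blow up in both time directions. This subset contains smooth data, constant outside a compact set, with energy arbitrarily close to $E_Q$.
\end{cor}

For localized data no quantitative condition is needed.

\begin{thm}\label{local}
Every smooth element of $\U$ which equals $(y_0,0)$ outside a compact set, with $y_0\notin\Sigma$, blows up in both time directions.
\end{thm}

A simple target to keep in mind is $\Sp\times\mathbb S^1$ with the metric $(2-\cos z)g_{\Sp}+dz^2$. Strictly stable spheres are in fact common.

\begin{cor}[Targets with Stable Blow-up]\label{targets}
Blow-up occurs for a nonempty open subset of the energy space in each of the following cases:
\begin{enumerate}[A)]
\item $\M$ is a closed three-manifold with $\pi_2(\M)\neq0$, and the metric is generic.
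\item $\M$ is closed and simply connected, $\dim\M\geq4$, $\pi_2(\M)\ne0$, and the metric is generic.
\item $\M$ is any closed manifold with $\dim\M\geq3$, and the metric lies in a certain nonempty open set.
\end{enumerate}
\end{cor}

\subsection{The Question of Necks}

Under \eqref{near} the solution stays close to a conformal copy of $Q$. Under \eqref{far} this bubble must be joined to the surrounding map by a neck of definite length, whose tension pulls the bubble inward. For the harmonic map heat flow, singularities with necks in warped product targets were constructed by Topping \cite{Top}.

A wave map can resist the tension. A spinning bubble feels a centrifugal force, and the virial identity allows the two forces to balance. The main work below is to show that such a balance cannot last, because the bubble radiates. This is Theorem~\ref{decay}, which states that at most times the excess energy near a concentrated bubble is smaller than the total excess by a power.

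In this respect the closest earlier results concern round targets. Grinis \cite{Gr} proved that necks carry no energy along a sequence of times, using the conservation laws of the sphere. Duyckaerts, Jia, Kenig and Merle \cite{DJKM} used his result, together with energy trapping near the bubble, to describe blow-up just above the threshold for $\M=\Sp$. Here we use no conservation law on the target.

We remark that our argument is by contradiction, and it gives no blow-up rate. It says nothing about stability when $\M=\Sp$, since \eqref{far} cannot hold in that case.

\section{Overview of the Proof}

The building blocks are (i) the coercivity of the energy near $Q$, (ii) resolvent bounds with a polynomial loss at low frequency, and (iii) the virial identity. They are combined as follows.

\step{1}{Trapping} If the energy exceeds $E_Q$ by at most $\ep$, then the solution is within $O(\se)$ of a bubble with center $\xi(t)$ and scale $\lambda(t)$. If the excess is smaller in some ball, we can cut the solution off there, pass to its rest frame, and start again with a smaller $\ep$. This is done in Section~\ref{s:trap}.

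\step{2}{Radiation damping} On a cylinder which is longer than it is wide by a small power of $1/\ep$, the solution is close on average to a linear wave. The estimates of Section~\ref{s:res} show that a linear wave of bounded energy cannot keep oscillating near the axis. In Section~\ref{s:lin} we conclude that the only significant kinetic energy comes from the translation of the bubble and from its dipole moment $\mu(t)$, and that $\mu$ is nearly affine in $t$.

\step{3}{Decay of the local excess} Since $|\mu|\approx\lambda$, a bubble which stays small has small $\dot\mu$. The virial identity then shows that the neck has little tension. This controls $O(\log\frac1\ep)$ dyadic scales. The remaining scales, whose number is not bounded in terms of $\ep$, are handled by induction. See Section~\ref{s:decay}.

\step{4}{Iteration} The distance from the surrounding map to $\Sigma$ keeps the bubble small, so Step 3 applies. We pass to a smaller cylinder, where $\ep$ is replaced by $\ep^{1+c/2}$ and this distance has hardly changed. This can be repeated forever, which is impossible for a smooth solution. See Section~\ref{s:proof}.

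\section{Wave-Maps Near a Stable Sphere}\label{s:trap}

Implicit constants depend only on $\M$ and $Q$. The parameter $\ep$ is always small, and $\ep_0$ is chosen last. We write $\partial=\nabla_{t,x}$, and $P(y)$ for the orthogonal projection onto $T_y\M$. We fix a smooth nonincreasing cutoff $\chi$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$.

Let $\mathcal Q$ be the compact family of maps $Q\circ O$, $O\in SO(3)$, viewed as maps on $\R^2$. Each composition of $Q$ with a M\"obius transformation has the form
\[
Q_g(x)=q\Big(\frac{x-\xi}\lambda\Big)\ ,\qquad g=(q,\xi,\lambda)\in\mathcal Q\times\R^2\times(0,\infty)\ .
\]
The transformation is determined by the map, because a M\"obius transformation which preserves an immersion is the identity near its fixed points. We set
\[
\|w\|_{g,R}^2=\int_{B(\xi,R)}|\nabla w|^2+\frac{\lambda^2|w|^2}{(\lambda^2+|x-\xi|^2)^2}\ dx\ ,\qquad \|w\|_g=\|w\|_{g,\infty}\ .
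\]
After rescaling, $\|\cdot\|_g$ is equivalent to the $H^1(\Sp)$ norm.

The Jacobi operator of a harmonic map $q$ acts on vector fields along $q$ by
\[
Lf=-D_jD_jf-R(f,\partial_jq)\partial_jq\ ,
\]
where $D$ is the pull-back connection. Its quadratic form $\mathfrak q$ is the Hessian of the energy. For $q\in\mathcal Q$ let $Z_1,\dots,Z_6$ be the Jacobi fields given by a basis of conformal vector fields. No nontrivial combination of them vanishes on a disc. Hence strict stability gives, for $g=(q,0,1)$,
\begin{equation}\label{coer}
\|f\|_g^2\lesssim\mathfrak q(f)+\sum_i\Big|\int\chi(|y|)\,f\cdot Z_i\,dy\Big|^2\ .
\end{equation}

Fix a small $\delta_1>0$. By an \emph{$\ep$-bubble} on a time interval we mean a smooth wave map $u$, constant for large $|x|$, such that $\E[u]\le E_Q+\ep$, and such that $\|u(t)-Q_g\|_g\le\delta_1$ for some $t$ and $g$.

\begin{lem}\label{mod}
An $\ep$-bubble can be written as $u(t)=Q_{g(t)}+w(t)$, with $g(t)$ smooth and
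\begin{equation}\label{orth}
\int\chi(|y|)\,w(t,\xi+\lambda y)\cdot Z_i(y)\,dy=0\ ,\qquad i=1,\dots,6\ .
\end{equation}
Moreover:
\begin{enumerate}[a)]
\item $\|w\|_g^2\approx\frac12\int|\nabla u|^2-E_Q$. In particular $\|w\|_g+\|u_t\|_{L^2}\lesssim\se$.
\item $|\dot\xi|+|\dot\lambda|+\lambda|\dot q|\lesssim\se$, and for each $v\in\R^2$
\begin{equation}\label{vel}
|\dot\xi-v|\lesssim\|u_t+v\cdot\nabla Q_g\|_{L^2(B(\xi,2\lambda))}+\ep\ .
\end{equation}
\item If a second $\ep$-bubble has the same Cauchy data at time $t$ in $B(\xi(t),C\lambda(t))$, with $C$ large, then it has the same $g(t)$ and $\dot g(t)$.
\end{enumerate}
\end{lem}

\begin{proof}
Near any $Q_g$, the implicit function theorem gives a locally unique parameter for which \eqref{orth} holds. Rescale so that $Q_g=q$, and work on $\Sp$. Split $w=w^\top+w^\perp$ with $w^\top=P(q)w$. Since $q$ and $q+w$ take values in $\M$,
\begin{equation}\label{perp}
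|w^\perp|\lesssim|w|^2\ ,\qquad|\partial w^\perp|\lesssim|w||\partial w|+|w|^2\ .
\end{equation}
More precisely $w^\perp=\frac12\mathrm{II}(w^\top,w^\top)+O(|w|^3)$, where $\mathrm{II}$ is the second fundamental form. The tangential part of $\nabla w^\perp$ is $O(|w^\perp|)$, and the normal part of $\nabla w^\top$ is $O(|w|)$. Therefore $\nabla w^\top\cdot\nabla w^\perp=O(|w|^2|\nabla w|+|w|^3)$. By the Gauss equation and Sobolev's inequality,
\begin{align*}
\frac12\int|\nabla u|^2-E_Q&=\frac12\int|\nabla w|^2-\int\Delta q\cdot w^\perp\\
&=\frac12\mathfrak q(w^\top)+\frac12\int|\nabla w^\perp|^2+O(\|w\|_g^3)\ .
\end{align*}
With \eqref{coer} this proves a) as long as $\|w\|_g\lesssim\delta_1$.

Differentiating \eqref{orth} in time gives a nondegenerate linear system for $\dot g$. Its right hand side consists of the pairings of $u_t$ with $\chi Z_i$, and its coefficients differ by $O(\se)$ from those with $w=0$. This gives b). The scale cannot tend to zero while $u$ is smooth, so the decomposition extends to all times by continuity.

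In c), the two maps $Q_g$ and $Q_{g'}$ are close on a ball which carries most of their energy. So $g'$ is close to $g$, and the claim follows from local uniqueness in \eqref{orth}.
\end{proof}

We record two consequences. First, Poincar\'e's inequality gives
\begin{equation}\label{mean}
\|w\|_{L^2(B(\xi,r))}\lesssim\se\,r\log(2r/\lambda)\ ,\qquad r\geq\lambda\ .
\end{equation}
Second, each $q\in\mathcal Q$ has an expansion $q(y)=p+D_q\,y/|y|^2+O(|y|^{-2})$ at infinity, where $D_q:\R^2\to\R^N$ is linear and injective. We define the \emph{dipole moment} $\mu(t)=\lambda D_q$. Then $|\mu|\approx\lambda$ and $|\dot\mu|\lesssim\se$. For $|x-\xi|\geq\lambda$ we have
\begin{equation}\label{tail}
\partial_tQ_g=\dot p+\dot\mu\,\frac{x-\xi}{|x-\xi|^2}+O\Big(\frac{\se\,\lambda}{|x-\xi|^2}\Big)\ ,
\end{equation}
and this expansion may be differentiated in $x$.

The \emph{internal kinetic energy} and the \emph{local excess} are
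\[
\kk(t,R)=\|u_t+\dot\xi\cdot\nabla Q_g\|^2_{L^2(B(\xi,R))}\ ,\qquad
\ee(t,R)=\kk(t,R)+\|w\|_{g,R}^2+\frac{\lambda^2}{R^2}\ .
\]
Note that $\ee(t,R)\lesssim\ep$ if $\lambda\le\se R$. We compare $\ee$ with the Lorentz invariant mass $\mass[u]=(\E[u]^2-|\mathcal P|^2)^{1/2}$, where $\mathcal P_j=-\int u_t\cdot\partial_ju$ is the momentum.

\begin{lem}\label{masslem}
For an $\ep$-bubble and any $t$,
\[
C^{-1}\ee(t,\infty)-C\ep^{3/2}\le\mass[u]-E_Q\le C\ee(t,\infty)+C\ep^{3/2}\ .
\]
\end{lem}

\begin{proof}
Write $u_t=-v\cdot\nabla Q_g+h$ with $h$ orthogonal to $\partial_1Q_g$ and $\partial_2Q_g$. By conformality $\int\partial_iQ_g\cdot\partial_jQ_g=E_Q\delta_{ij}$. Hence $\mathcal P=E_Qv+O(\ep)$, and
\[
\mass[u]=\frac12\int|\nabla u|^2+\frac12\|h\|_{L^2}^2+O(\ep^{3/2})\ .
\]
Now use Lemma~\ref{mod} a) and \eqref{vel}.
\end{proof}

The next lemma allows us to restart the analysis in a ball.

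\begin{lem}\label{restart}
Let $u$ be an $\ep$-bubble on $[t_0-R,t_0+R]$ with $\lambda(t_0)\le\se R$, and let $e\geq\ee(t_0,R)+\ep^{3/2}$, $e\lesssim\ep$. There is a $Ce$-bubble $u'$ on $\{|t'|\le R/20\}$ with the following properties.
\begin{enumerate}[a)]
\item The coordinates $(t',x')$ are obtained by a Lorentz transformation of velocity $O(\se)$ with origin at $(t_0,\xi(t_0))$. The maps $u'$ and $u$ agree where $|x'|\le R/4$.
\item If $(t',x')$ are the coordinates of $(t,\xi(t))$, then $\lambda'(t')\approx\lambda(t)$ and $|\xi'(t')-x'|\lesssim\lambda(t)$.
\item With this correspondence, suppose that $|t'|,\rho\le R/100$, that $\lambda'(t')\le\sqrt e\rho$, and that $C\lambda(t)\le r\le\rho/10$. Then
\[
\ee(t,r)\lesssim\ee'(t',\rho)+\lambda(t)^2/r^2+\ep^{3/2}\ .
\]
\end{enumerate}
\end{lem}

\begin{proof}
At time $t_0$ the energy in the annulus $R/4\le|x-\xi|\le R$ is $O(e)$. So there is a circle, of radius between $R/2$ and $3R/4$, on which $u$ has oscillation $O(\sqrt e)$. Using a chart we extend the data smoothly from the inside of this circle, with additional energy $O(e)$, so that they are constant outside $B(\xi,R)$.

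The solution $\tilde u$ with these data exists for $|t-t_0|\le R/10$. Indeed, it equals $u$ where $|x-\xi(t_0)|\le R/2-|t-t_0|$, and the region $|x-\xi(t_0)|\geq R/4+|t-t_0|$ is covered by the small data theory. It is a $C\ep$-bubble, and its total excess $\ee(t_0,\infty)$ is $O(e)$. By Lemma~\ref{masslem}, $\mass[\tilde u]\le E_Q+Ce$.

Let $u'$ be $\tilde u$ in its rest frame, so that $\E[u']=\mass[\tilde u]$. In all intermediate frames the energy is at most $E_Q+C\ep$. Thus Lemma~\ref{mod} a) and continuity in the velocity show that $u'$ is a $Ce$-bubble. This gives a).

The ball $B(\xi,C\lambda)$ carries energy at least $\frac34E_Q$. By finite speed of propagation, the tilted ball with the same center and twice the radius carries at least $\frac23E_Q$. Hence $\lambda'\lesssim\lambda$ and $|\xi'-x'|\lesssim\lambda$. Reversing the roles of the two frames gives b).

For c), cut $u'$ off at time $t'$ and radius $\rho$ as above, and return to the original frame. We obtain a $C\ep$-bubble of mass at most $E_Q+C\ee'(t',\rho)+C\ep^{3/2}$, which agrees with $u$ near $\{t\}\times B(\xi(t),\rho/10)$. Now apply Lemma~\ref{masslem} and Lemma~\ref{mod} c).
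\end{proof}

\section{Two Resolvent Estimates}\label{s:res}

In this section $\|\cdot\|$ is the $L^2(\R^2)$ norm, $r=|x|$, and $s=\frac34$. The first estimate is a Carleman inequality at the origin (compare \cite[Section 14.7]{Ho}), joined to a limiting absorption bound at infinity. We prove it by the one dimensional energy method used in \cite{Da}.

\begin{lem}\label{flat}
Let $m\geq\frac32$ and $\theta_\pm=\min(r^m,r^{\pm s})$. For $\omega>0$ and $f\in C_c^\infty(\R^2\setminus\{0\})$,
\[
\|\theta_-(\omega|f|+|\nabla f|)\|\lesssim_m(1+\omega^{-C_m})\,\|\theta_+(\Delta+\omega^2)f\|\ .
\]
\end{lem}

\begin{proof}
Rescaling $x$ by a factor $k$ changes the weights by at most a power of $k$. So we may assume that $\omega$ is large, depending on $m$.

Let $\phi(r)$ be nondecreasing, equal to $(m-\frac32)\log r$ for $r\le1$, and constant for $r\geq2$. Let $b(r)$ equal $r^2$ for $r\le2$, with $0<b'\le2b/r$ everywhere and $b'\approx r^{-2s}$ for large $r$. Set $\psi=\phi'^2-\phi''$ and $H=-\partial_\vartheta^2-\frac14$, where $\vartheta$ is the polar angle. Then $v=e^\phi r^{1/2}f$ satisfies
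\[
v''-2\phi'v'+(\omega^2+\psi)v-r^{-2}Hv=G\ ,\qquad G=e^\phi r^{1/2}(\Delta+\omega^2)f\ .
\]
With norms in $L^2(d\vartheta)$, let $F=|v'|^2+(\omega^2+\psi)|v|^2-r^{-2}\la Hv,v\ra$. Then
\begin{align*}
(bF)'={}&2b\,\mathrm{Re}\la G,v'\ra+(4b\phi'+b')|v'|^2+\big(b'\omega^2+(b\psi)'\big)|v|^2\\
&+(2b/r-b')\,r^{-2}\la Hv,v\ra\ .
\end{align*}
The function $(b\psi)'$ is supported in $[1,2]$. The last term vanishes for $r\le2$, and is at least $-Cb'|v|^2$ for $r\geq2$. Integrating in $r$, we obtain for large $\omega$
\[
\int b'\big(|v'|^2+\omega^2|v|^2\big)\,dr\lesssim\int\frac{b^2}{b'}|G|^2\,dr\ .
\]
Thus $\omega\|\min(r^{m-1},r^{-s})f\|\lesssim\|\theta_+(\Delta+\omega^2)f\|$. The gradient bound follows on pairing the equation with $\theta_-^2f$.
\end{proof}

\begin{lem}\label{curved}
Let $q\in\mathcal Q$. For $\omega>0$ and compactly supported smooth vector fields $f$ along $q$,
\[
\|\la r\ra^{-s}(\omega|f|+|\nabla f|)\|\lesssim(1+\omega^{-C})\,\|\la r\ra^s(L-\omega^2)f\|\ .
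\]
\end{lem}

\begin{proof}
Viewing $f$ as a vector valued function, we have
\begin{equation}\label{pert}
|(L+\Delta)f|\lesssim\la r\ra^{-2}|\nabla f|+\la r\ra^{-3}|f|\ .
\end{equation}
For $\omega$ bounded below, the estimate is the classical limiting absorption principle for short range perturbations of the Laplacian; see \cite{Ag} and \cite[Chapter 14]{Ho}. Its proof applies to systems with scalar principal part. On compact intervals it rests on the absence of positive eigenvalues. For large $\omega$ it follows from the Morawetz commutator written with covariant derivatives, since the curvature and the potential are $O(\la r\ra^{-4})$.

It remains to consider small $\omega$. The operator $L$ is Fredholm between weighted Sobolev spaces with non-indicial weights \cite{LM}. A solution of $Lf=0$ with $\la r\ra^{3/2}f\in L^2$ extends to a Jacobi field on $\Sp$ which vanishes to third order at $\infty$. It is therefore zero, by strict stability. Hence, for compactly supported $f$,
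\begin{equation}\label{static}
\|\la r\ra^{3/2}(|f|+\la r\ra|\nabla f|)\|\lesssim\|\la r\ra^{7/2}Lf\|\ .
\end{equation}
Let $\mathcal G=\|\la r\ra^s(L-\omega^2)f\|$. For a small fixed $c>0$ put
\begin{align*}
\mathcal I&=\|\la r\ra^{3/2}(|f|+\la r\ra|\nabla f|)\|_{L^2(\omega r\le c)}\ ,\\
\mathcal O&=\|(\omega r)^{-s}(|f|+\omega^{-1}|\nabla f|)\|_{L^2(\omega r\geq c)}\ .
\end{align*}
Apply \eqref{static} to $\chi(\omega r/c)f$. The term $\omega^2f$ is absorbed because $c$ is small, and we get
\[
\mathcal I\lesssim\omega^{-3/2}\mathcal O+\omega^{-C}\mathcal G\ .
\]
Next apply Lemma~\ref{flat}, with $m=\frac92$ and frequency $1$, to $(1-\chi(r))f$ in the variable $\omega x$. By \eqref{pert},
\[
\mathcal O\lesssim\omega^{5/2}\mathcal I+\omega\,\mathcal O+\omega^{-C}\mathcal G\ .
\]
For small $\omega$ these two bounds give $\mathcal I+\mathcal O\lesssim\omega^{-C}\mathcal G$.
\end{proof}

\section{Radiation Damping}\label{s:lin}

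Fix $\varphi\in C_c^\infty(-1,1)$ with integral one and with a large number of vanishing moments. We write $f_\sigma$ for the convolution of $f$ in time with $\sigma^{-1}\varphi(\cdot/\sigma)$. Let
\[
A\approx\ep^{-\kappa}\ \text{ be a power of two}\ ,\qquad B=A^K\ .
\]
Here $K$ is a large integer and $\kappa>0$ is small. Both are fixed in the next proof, and do not depend on $\ep$.

\subsection{Linearization on long cylinders}

Let $u$ be an $\ep$-bubble with $\xi(0)=0$, and let $r=|x|$. We consider two cases.
\begin{enumerate}[(i)]
\item \textbf{Core.} Here $1\le\lambda(0)\le2$. We set $\Lambda=B^2$, $\Omega=\{r\le\Lambda\}$ and $q_0=Q_{g(0)}$.
\item \textbf{Neck.} Here $\lambda(0)\le1/B$. We set $\Lambda=A$ and $\Omega=\{1/\Lambda\le r\le\Lambda\}$. If $\lambda(0)\geq\ep$ we take $q_0=Q_{g(0)}$. Otherwise $q_0$ is the point of $\M$ nearest to the mean of $u(0)$ over $\{1\le r\le2\}$.
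\end{enumerate}
In both cases $L$ is the Jacobi operator of $q_0$, and a bar denotes $\bar f=f_{\Lambda^{10}}$. We put $S=\Lambda^{C_1}$ for a large constant $C_1$, and assume that $u$ is defined for $|t|\le20S$.

\begin{prop}\label{lin}
There are vector fields $Y(t)$ along $q_0$ such that
\[
\|LY(t)\|_{L^2(\Omega)}\lesssim\Lambda^{-10}\se\quad\text{for }|t|\le S\ ,
\]
and
\begin{equation}\label{slow}
\frac1S\int_{-S}^S\|\partial(u-\bar u)\|^2_{L^2(\Omega)}+\|u-q_0-Y\|_{H^1(\Omega)}^2\ dt\lesssim\Lambda^{-100}\ep\ .
\end{equation}
\end{prop}

\begin{proof}
We use a length $\delta=S^{-C_2}$. The constants are chosen in the order $C_2$, the exponent $m$ of Lemma~\ref{flat}, $\varphi$, $C_1$, $K$, $\kappa$. The exponent in a factor $S^C$ is independent of all these choices.

We work for $|t|\le10S$ on $\mathcal D=\{r\le10S\}$, from which we remove $\{r<1/(10S)\}$ in the neck case. The first few derivatives of $q_0$ are bounded on $\mathcal D$. In the neck case they are $O(S^C/B)$.

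Let $w_0=u-q_0$. By Lemma~\ref{mod}, \eqref{mean} and \eqref{tail}, at each time
\begin{gather}
\|w_0\|_{H^1(\mathcal D)}\lesssim S^C\se\ ,\label{crude}\\
\|\partial_tw_0\|_{L^2(\mathcal D)}+\|\nabla w_0\|_{L^2(r\approx S)}\lesssim\se\ ,\qquad\|w_0\|_{L^2(\mathcal D)}\lesssim S\se\log\tfrac1\ep\ .\label{sharp}
\end{gather}
For the last bound, check it at $t=0$ and integrate the bound on $\partial_tw_0$.

\step{1}{An approximate linear wave} We expand the equation $\Box u=\mathrm{II}(u)(u_t,u_t)-\mathrm{II}(u)(\partial_ju,\partial_ju)$ about $q_0$, project by $P(q_0)$, and use \eqref{perp}. The operator $P(q_0)\Box(1-P(q_0))$ has order one. Hence $w_0^\top=P(q_0)w_0$ satisfies
\[
|(\partial_t^2+L)w_0^\top|\lesssim|w_0|^2+|\partial w_0|^2\ .
\]
The right hand side is $O(S^C\ep)$ in $L^\infty L^1$.

Mollify $w_0^\top$ in space and time at scale $\delta$, apply $P(q_0)$, and call the result $W$. Commuting the mollifier with the coefficients of the lower order terms costs $\delta$ times the norms in \eqref{crude} and \eqref{sharp}. Thus
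\begin{equation}\label{Weq}
\|(\partial_t^2+L)W\|_{L^\infty L^2}\lesssim S^C(\delta\se+\delta^{-C}\ep)\ .
\end{equation}
Also $W$ obeys \eqref{crude} and \eqref{sharp}, and $\|W\|_{C^3}\lesssim S^C\delta^{-C}\se$.

Let $U$ be the nearest point projection of $q_0+W$ to $\M$. Then $U$ is bounded in $C^2$, and $U-q_0-W$ is $O(S^C\delta^{-C}\ep)$ in $C^2$. The error $\mathcal R=P(U)\Box U$ obeys the bound in \eqref{Weq}. The difference $h=u-U$ satisfies
\begin{equation}\label{hb}
\|h\|_{L^\infty L^2}\lesssim S^C\delta\se\ ,\quad\|\partial h\|_{L^\infty L^2}\lesssim S^C\se\ ,\quad\|h_t\|_{L^\infty L^2}\lesssim\se\ .
\end{equation}

We also need a pointwise bound. On cubes of side $c/S$ the energy of $u$ is small. By the small data theory, $u$ is bounded in $X^{1,1/2}_\infty$ after rescaling and localizing to such a cube; see \cite{Tat} and \cite[Section 5]{ST2}. The $L^5L^\infty$ Strichartz estimate then bounds $u$ in $L^2_tC^{1/8}_x$. Interpolating with \eqref{hb} gives, for an absolute $\alpha>0$,
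\begin{equation}\label{hinf}
\|h\|_{L^1L^\infty}\lesssim S^C\ep^{\alpha}\ .
\end{equation}

\step{2}{High frequencies} We use a relative energy argument, in the spirit of Struwe \cite{Str}. Write $\Box h=\nu-\mathcal R$, where $\nu=\Box u-(1-P(U))\Box U$. Then
\[
|\nu|\lesssim|h|+|\partial h|+|\partial h|^2\ ,\qquad|P(u)\nu|\lesssim|h|\ .
\]
Moreover $(1-P(u))\partial h=-(1-P(u))\partial U=O(|h|)$. Hence
\[
|\nu\cdot\partial h|+|\nu\cdot h|\lesssim|h|\big(|h|+|\partial h|+|\partial h|^2\big)\ .
\]
By \eqref{Weq}, \eqref{hb} and \eqref{hinf}, with $C_2$ large and $\kappa$ small, the expressions $\Box h\cdot\partial h$ and $\Box h\cdot h$ are $O(S^{-C'}\ep)$ in $L^1_{t,x}$. Here $C'$ is as large as we wish. The same holds for $|h||\partial h|$.

Let $\zeta$ and $X=X^k\partial_k$ be a compactly supported function and vector field, with derivatives of size $O(S^C)$. Multiplying $\Box h$ by $\zeta h$ and by $Xh$, we get
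\begin{gather}
\iint\zeta\,(|\nabla h|^2-|h_t|^2)=O(\ep)\ ,\label{lag}\\
\iint\partial_jX^k\,\partial_jh\cdot\partial_kh-h_t\cdot(\partial_tX)h=O(\ep)\ .\label{mor}
\end{gather}
In \eqref{mor} the term containing $\operatorname{div}X$ has been removed by \eqref{lag}.

Choose a smooth convex radial function $\psi$ with $|\nabla\psi|\le1$ and $\nabla^2\psi\gtrsim\Lambda^{-C}$ near $\Omega$. In the neck case let it vanish for $r\le1/(4\Lambda)$. Take $X=\chi(|t|/3S)\chi(r/S)\nabla\psi$. By \eqref{lag} and \eqref{hb}, the integral of $|\partial h|^2$ over the support of $X$ is $O(S\ep)$. So the terms in \eqref{mor} with a derivative on the cutoffs are $O(\ep)$. Using \eqref{lag} once more to recover $h_t$, we conclude that
\begin{equation}\label{high}
\int_{-2S}^{2S}\int_\Omega|\partial h|^2\lesssim\Lambda^C\ep\ .
\end{equation}

\step{3}{The linear wave} Let $V=\chi(|t|/2S)\chi(r/S)W$, multiplied in the neck case by $1-\chi(Sr)$. By \eqref{Weq} and \eqref{sharp}, in the core case
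\[
\|\la r\ra^s(\partial_t^2+L)V\|_{L^2_{t,x}}\lesssim S^{s-\frac12}\se\log\tfrac1\ep\ .
\]
In the neck case the same bound holds for $\|\theta_+\Box V\|_{L^2_{t,x}}$. Indeed, the inner cutoff contributes $S^{C-m}\se$, and $L+\Delta$ contributes $S^C\se/B$.

Take the Fourier transform in time, and apply Lemma~\ref{curved} or Lemma~\ref{flat}. The symbol $1-\hat\varphi(\Lambda^{10}\omega)$ vanishes to high order at $\omega=0$, and so cancels the factor $\omega^{-C}$. We obtain
\begin{equation}\label{mid}
\iint_{\R\times\Omega}|V-\bar V|^2+|\partial(V-\bar V)|^2\lesssim\Lambda^{C_3}S^{1/2}\ep\log^2\tfrac1\ep\ ,
\end{equation}
with $C_3$ independent of $C_1$.

Finally set $Y=\bar W$. Since $\|\partial_t^2\bar W\|_{L^2}\lesssim\Lambda^{-10}\se$, the bound on $LY$ follows from \eqref{Weq}. Since $u-q_0=W+h+(U-q_0-W)$, the bound \eqref{slow} follows from \eqref{hb}, \eqref{high} and \eqref{mid} when $C_1$ is large.
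\end{proof}

\subsection{Consequences at each scale}

Now let $u$ be an $\ep$-bubble on $[-2,2]$. All time integrals in this subsection are restricted to $|t|\le\frac32$. We write $r=|x-\xi(t)|$ and $\A_R=\{R/4\le r\le4R\}$.

\begin{prop}\label{neck}
Let $R\le\se$ and $I_R=\{\lambda(t)\le R/B\}$. There is a function $a_R(t)\in\R^N$ such that
\begin{align}
\int_{I_R}\|\nabla(w-a_R\log r)\|^2_{L^2(\A_R)}\,dt&\lesssim A^{-2}\ep\ ,\label{n1}\\
\int_{I_R}\|u_t+\dot\xi\cdot\nabla Q_g\|^2_{L^2(\A_R)}\,dt&\lesssim A^{-2}\ep+\int_{I_R}|\dot\mu_{A^{10}R}|^2\,dt\ ,\label{n2}\\
\int_{I_R}|\mu-\mu_{A^{10}R}|^2\,dt&\lesssim\ep R^2\ .\label{n3}
\end{align}
\end{prop}

\begin{proof}
Cover $I_R$, with bounded overlap, by intervals of length $2SR$ centered at points of $I_R$. It suffices to prove the averaged bounds on each interval. After rescaling to $R=1$ we are in the neck case of Proposition~\ref{lin}. Throughout the interval $\lambda\lesssim1/B$ and $|\xi|\lesssim\se S$.

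We have $w=Y-(Q_g-q_0)+(u-q_0-Y)$. The function $Y-(Q_g-q_0)$ has Laplacian $O(A^{-10}\se)$ in $L^2(\Omega)$. Here we use that $\Delta Q_g=O(\lambda^2r^{-4})$ and $\partial_t\Delta Q_g=O(\se\lambda r^{-4})$. Solving a Dirichlet problem on $\Omega$, we write $w(t)$ as a harmonic function plus a remainder. By \eqref{slow}, the Dirichlet integral of the remainder has time average $O(A^{-18}\ep)$. The harmonic function therefore has average Dirichlet integral $O(\ep)$ on $\Omega$. Its Fourier modes other than the radial one are smaller by a factor $A^{-1}$ on $\A_1$. This proves \eqref{n1}.

Next, $\|\nabla\partial_t\bar w\|_{L^2}\lesssim A^{-10}\se$. By \eqref{tail} and Poincar\'e's inequality,
\[
\partial_t\bar u=c(t)+\dot{\bar\mu}\,\frac x{|x|^2}+O_{L^2(\Omega)}(A^{-5}\se)
\]
for some vector $c(t)$. The left hand side is $O(\se)$ in $L^2$. Restricting to $|x|\approx A$ we get $|c|\lesssim\se/A$. Together with \eqref{slow}, and $\|\nabla Q_g\|_{L^2(\A_1)}\lesssim1/B$, this proves \eqref{n2}.

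Finally, \eqref{tail} shows that on $\A_1$
\[
\nabla(Q_g-\overline{Q_g})=(\mu-\bar\mu)\nabla\frac x{|x|^2}+O(A^{10}\se/B)\ .
\]
Since $\|\nabla w\|_{L^2}\lesssim\se$, we get $|\mu-\bar\mu|\lesssim\se+\|\nabla(u-\bar u)\|_{L^2(\Omega)}$. This proves \eqref{n3}.
\end{proof}

\begin{prop}\label{core}
Let $\ell\le\ep$, $R=4B\ell$ and $I^\ell=\{\ell\le\lambda(t)<2\ell\}$. Then
\begin{align}
\int_{I^\ell}\kk(t,R)\,dt&\lesssim B^{-1}\ep+\log B\int_{I^\ell}|\dot\mu_{B^{20}\ell}|^2\,dt\ ,\label{c1}\\
\int_{I^\ell}\|w\|_{g,R}^2\,dt&\lesssim B^{-1/2}\ep+\se\log B\int_{I^\ell}\|\nabla w\|_{L^2(\A_R)}\,dt\ .\label{c2}
\end{align}
\end{prop}

\begin{proof}
By covering and rescaling we reduce to the core case of Proposition~\ref{lin}, with $\ell=1$. There $g(t)-g(0)=O(\se S)$.

Since $Q$ is an immersion, $(\dot\lambda,\dot q)$ is a linear function of $(\dot p,\dot\mu)$, with coefficients which are smooth in $g$. We freeze these coefficients at $t=0$. By \eqref{mean} we also have $\|\partial_t\bar w\|_{L^2(\Omega)}\lesssim\Lambda^{-8}\se$. Hence, with $v=\dot{\bar\xi}$,
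\[
\partial_t\bar u=-v\cdot\nabla q_0+\dot{\bar p}+O\Big(\frac{|\dot{\bar p}|+|\dot{\bar\mu}|}{\la x\ra}\Big)+O_{L^2(\Omega)}(\Lambda^{-8}\se)\ .
\]
Restricting to $|x|\approx\Lambda=B^2$ gives $|\dot{\bar p}|\lesssim B^{-2}\se$. Thus
\[
\|\partial_t\bar u+v\cdot\nabla Q_g\|^2_{L^2(B(\xi,R))}\lesssim B^{-2}\ep+|\dot{\bar\mu}|^2\log B\ .
\]
Now \eqref{c1} follows from \eqref{slow} and \eqref{vel}.

For \eqref{c2}, write $Q_g-q_0=Z+O(\ep S^2)$ in $C^1$, where $Z$ is a Jacobi field along $q_0$. Put $Y_1=Y-Z$. By \eqref{slow},
\[
\|w-Y_1\|_{H^1(\Omega)}\le\Lambda^{-10}\se
\]
outside a set of times of relative measure $O(\Lambda^{-80})$. On that set we use $\|w\|_g^2\lesssim\ep$.

At the other times let $c$ be the mean of $w$ over $\A_R$, so that $|c|\lesssim\se\log B$. Define
\[
f=P(q_0)\big(c+\chi(|x|/R)(Y_1-c)\big)\ ,\qquad\chi_1=\chi(2|x|/R)\ .
\]
Then $f=Y_1$ for $|x|\le R$, and
\[
\|\nabla f\|_{L^2(|x|\geq R/2)}\lesssim\|\nabla w\|_{L^2(\A_R)}+B^{-1}\se\log B\ .
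\]
We split $\mathfrak q(f)=\mathfrak q(f,\chi_1f)+\mathfrak q(f,(1-\chi_1)f)$. The first term equals $\la LY_1,\chi_1Y_1\ra=O(\Lambda^{-8}\ep)$. The second only involves $|x|\geq R/2$, and is bounded by
\[
\se\log B\,\|\nabla f\|_{L^2(|x|\geq R/2)}+B^{-2}\ep\log^2B\ .
\]
By \eqref{orth}, the integrals in \eqref{coer} are $O(\Lambda^{-10}\se)$. So \eqref{coer} gives \eqref{c2}.
\end{proof}

\section{Decay of the Local Excess}\label{s:decay}

\begin{thm}\label{decay}
There are $c,\ep_0>0$ such that for $\ep\le\ep_0$ every $\ep$-bubble on $[-2,2]$ satisfies
\begin{equation}\label{dec}
\int_{\{|t|\le1,\ \lambda(t)\le\ep^3\}}\ee(t,\ep^2)\,dt\le\ep^{1+c}\ .
\end{equation}
\end{thm}

We take $c=\kappa/10$. The proof is by induction on the least integer $n\geq0$ such that $\lambda\geq2^{-n}$ on $[-2,2]$, for all $\ep\le\ep_0$ at once. If $n=0$ the domain of integration is empty. So we fix $u$, and assume the theorem for all smaller $n$. No constant below depends on $n$.

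\subsection{The smallest scales}

Let $r_j=\ep^{1+5j}$ for $0\le j\le5$, and
\[
X_j=\int_{\{|t|\le1+2^{-j-1},\ \lambda(t)\le\ep r_j\}}\ee(t,r_j)\,dt\ .
\]
Then $X_0\lesssim\ep$. We claim that
\begin{equation}\label{Xj}
X_{j+1}\lesssim\ep^cX_j+\ep^{3/2}\ .
\end{equation}
Fix $t_0$ in the domain of $X_j$, and put $T=\ep r_j$ and $e=\ee(t_0,r_j)+\ep^{3/2}$. Lemma~\ref{restart} with $R=r_j$ gives an $e'$-bubble $u'$, with $e'=Ce$. If $e'>\ep$ we take instead $u'=u$ and $e'=\ep$. In either case $\ep^{3/2}\le e'\le\ep$ and $e'\lesssim e$.

Rescale the interval $|t'|\le4T$ to $[-2,2]$. By Lemma~\ref{restart} b), the minimum of the scale is then at least twice that of $u$. So the induction hypothesis applies to $u'$. We transfer its conclusion to $u$ by Lemma~\ref{restart} c), with $\rho=2e'^2T$ and $r=r_{j+1}=\ep^4T$. Since $\ep^5\ll e'^3$ and $\ep^4\ll e'^2$, this gives
\[
\frac1T\int_{\{|t-t_0|\le T,\ \lambda(t)\le\ep r_{j+1}\}}\ee(t,r_{j+1})\,dt\lesssim e^{1+c}+\ep^{3/2}\lesssim\ep^c\,\ee(t_0,r_j)+\ep^{3/2}\ .
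\]
If $t$ is in the domain of $X_{j+1}$ and $|t-t_0|\le T$, then $t_0$ is in the domain of $X_j$, because $|\dot\lambda|\lesssim\se$. Integrating in $t_0$ proves \eqref{Xj}.

Let $r_*$ be the largest dyadic number not exceeding $r_5$. We have shown that
\begin{equation}\label{inner}
\int_{\{|t|\le1,\ \lambda\le\ep r_*\}}\ee(t,r_*)\,dt\lesssim\ep^{1+5c}\ .
\end{equation}

\subsection{Intervals of confinement}

For $\sigma\le\se$ we may restate \eqref{n3} as
\begin{equation}\label{zyg}
\int_{\{\lambda\le\sigma/(A^{10}B)\}}|\mu-\mu_\sigma|^2\,dt\lesssim A^{-20}\ep\,\sigma^2\ .
\end{equation}
Let $\sigma_0\approx\ep$ be dyadic. Divide $[-1,1]$ into intervals $J$ of length $\sigma_0$, and keep only those which meet $\{\lambda\le\ep^3\}$. On the tripled interval $3J$ we have $\lambda\lesssim\se\sigma_0$.

Apply \eqref{zyg} with $\sigma=A^5\sigma_0$. Since $|\ddot\mu_\sigma|\lesssim\se/\sigma$, on $3J$ the function $\mu_\sigma$ is within $O(A^{-5}\se\sigma_0)$ of an affine function $\mu^J$. By Chebyshev's inequality we may discard intervals of total length $O(A^{-1})$, so that on the remaining ones
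\[
\frac1{\sigma_0}\int_{3J}|\mu-\mu^J|^2\,dt\lesssim A^{-9}\ep\,\sigma_0^2\ .
\]
The function $\mu-\mu^J$ has Lipschitz constant $O(\se)$. Hence $|\mu-\mu^J|\lesssim A^{-3}\se\sigma_0$ on $3J$.

Recall that $|\mu|\approx\lambda$. If $|\dot\mu^J|\geq A^{-2}\se$, then $\{\lambda\le\ep^3\}$ fills a fraction $O(A^{-1})$ of $J$. We discard these intervals too. Let $G$ be the union of those which are left. Then
\begin{equation}\label{good}
\big|\{|t|\le1,\ \lambda\le\ep^3\}\setminus G\big|\lesssim A^{-1}\ ,
\end{equation}
and
\begin{equation}\label{conf}
\lambda\lesssim A^{-2}\se\,\sigma_0\ ,\qquad|\dot\mu_{\sigma_0}|\lesssim A^{-2}\se\qquad\text{on }G\ .
\end{equation}

\subsection{The kinetic energy}

We have the identity
\[
\mu_\sigma-\mu_{2\sigma}=(\mu-\mu_{2\sigma})_\sigma-(\mu-\mu_\sigma)_{2\sigma}\ .
\]
Differentiating it and using \eqref{zyg}, we get
\[
\int_{\{|t|\le1,\ \lambda\le\sigma/(2A^{10}B)\}}|\dot\mu_\sigma-\dot\mu_{2\sigma}|^2\,dt\lesssim A^{-20}\ep\ .
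\]
We sum over the $O(\log\frac1\ep)$ dyadic scales between $\sigma$ and $\sigma_0$, and use \eqref{conf}. For dyadic $\sigma\in[\ep^{30},A^{10}\sigma_0]$ this gives
\begin{equation}\label{mudot}
\int_{G\cap\{\lambda\le\sigma/(2A^{10}B)\}}|\dot\mu_\sigma|^2\,dt\lesssim A^{-2}\ep\ .
\end{equation}

Set $R_1=\sigma_0/A$. For $t\in G$ define a dyadic radius $R(t)\le R_1$ as follows. If $\lambda(t)\le\ep r_*$, let $R(t)=r_*$. Otherwise let $R(t)=4B\ell$, where $\ell$ is dyadic and $t\in I^\ell$. In both cases $\lambda(t)\le R(t)/(2B)$.

The ball $B(\xi,2R_1)$ is covered by $B(\xi,R(t))$ and the annuli $\A_R$ with dyadic $R\in[R(t),R_1]$. Only $O(\log\frac1\ep)$ values of $R$ and $\ell$ occur. We use \eqref{inner} or \eqref{c1} on the ball, and \eqref{n2} on the annuli. By \eqref{mudot},
\begin{equation}\label{kin}
\int_G\kk(t,2R_1)\,dt\lesssim\ep^{1+5c}+A^{-2}\ep\log^2\tfrac1\ep\lesssim\ep^{1+5c}\ .
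\end{equation}

\subsection{The virial identity}

Let $r=|x-\xi(t)|$, $\chi_1=\chi(r/R_1)$, and
\[
\mathcal V(t)=\int\chi_1\,u_t\cdot\big((x-\xi)\cdot\nabla u\big)\,dx\ .
\]
On $G$ we have $\lambda/R_1\lesssim\se/A$. Therefore
\[
|\mathcal V|\lesssim\se\big(\lambda\log^{1/2}(R_1/\lambda)+R_1\se\big)\lesssim R_1\ep\ .
\]
Conservation of the energy-momentum tensor gives
\begin{align*}
\dot{\mathcal V}={}&-\int\chi_1\,u_t\cdot(u_t+\dot\xi\cdot\nabla u)\,dx\\
&+\frac12\int r|\partial_r\chi_1|\big(|u_t|^2+|u_r|^2-r^{-2}|u_\vartheta|^2\big)\,dx+O(\ep^{3/2})\ ,
\end{align*}
where the error comes from the motion of the cutoff. The first integral is $O(\se\,\kk(t,2R_1)^{1/2}+\ep^{3/2})$. The second is at least
\[
C^{-1}|a_{R_1}|^2-C\|\nabla(w-a_{R_1}\log r)\|^2_{L^2(\A_{R_1})}-CA^{-2}\ep\ .
\]
We integrate over each interval $J\subset G$ and sum. The boundary terms contribute $O(R_1\ep/\sigma_0)=O(A^{-1}\ep)$. By \eqref{n1} and \eqref{kin},
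\begin{equation}\label{tension}
\int_G|a_{R_1}|^2\,dt\lesssim\ep^{1+5c/2}\ .
\end{equation}

\subsection{The potential energy}

Consecutive annuli overlap. So by \eqref{n1} the integral of $|a_R-a_{2R}|^2$ over $I_R$ is $O(A^{-2}\ep)$. With \eqref{tension} we obtain, for each dyadic $R\le R_1$,
\[
\int_{G\cap\{R(t)\le R\}}\|\nabla w\|^2_{L^2(\A_R)}\,dt\lesssim\ep^{1+5c/2}\ .
\]
Inserting this in \eqref{c2}, summing in $\ell$, and using \eqref{inner}, we get
\[
\int_G\|w\|^2_{g,R(t)}\,dt\lesssim\ep^{1+5c/4}\log^2\tfrac1\ep\ .
\]
By \eqref{mean}, the region $r\geq R(t)$ contributes $O(\ep/B)$ to the undifferentiated part of $\|w\|_g^2$. Since $\ep^2\le R_1$, these bounds and \eqref{kin} control the integral over $G$ in \eqref{dec}. On the remaining times we use \eqref{good} and $\ee(t,\ep^2)\lesssim\ep$. Altogether the left hand side of \eqref{dec} is
\[
O\big(\ep^{1+5c/4}\log^2\tfrac1\ep+A^{-1}\ep\big)\ .
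\]
This is at most $\ep^{1+c}$ if $\ep_0$ is small. The induction is complete, and Theorem~\ref{decay} is proved.\qed

\section{Proof of the Main Results}\label{s:proof}

\subsection{The iteration}

Let $u$ be an $\ep$-bubble on $[-2,2]$ such that $\lambda\le\ep^3$ on $[-1,1]$. By Theorem~\ref{decay} there is $t_1\in[-1,1]$ with $\ee(t_1,\ep^2)\le\ep^{1+c}$. We apply Lemma~\ref{restart} at $t_1$ with $R=\ep^2$, and rescale the length $\ep^2/100$ to $1$. The result $u^+$ is an $\ep^{1+c/2}$-bubble on $[-2,2]$, which we call a \emph{successor} of $u$. Its scale satisfies
\begin{equation}\label{succ}
\lambda^+(0)\le1\ ,\qquad\min_{[-2,2]}\lambda^+\geq2\min_{[-2,2]}\lambda\ .
\end{equation}
We measure the length of the neck by
\[
D(t,r)=\frac1{\pi r^2}\int_{B(\xi(t),r)}\dist(u(t,x),\Sigma)\,dx\ .
\]

\begin{prop}\label{none}
For $\ep\le\ep_0$ there is no $\ep$-bubble on $[-2,2]$ with $\lambda(0)\le1$ and $D(0,1)\geq\frac12\ep^{1/3}$.
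\end{prop}

\begin{proof}
Consider first an $\ep$-bubble with $\lambda(0)\le1$ and $D(0,1)\geq\frac14\ep^{1/3}$. Since $\dist(u,\Sigma)\le|w|$, \eqref{mean} gives
\[
D(t,r)\lesssim\se\log(2r/\lambda(t))\ ,\qquad r\geq\lambda(t)\ .
\]
Hence $\lambda(0)\le\ep^3$, and so $\lambda\lesssim\se$ on $[-2,2]$. The bounds on $u_t$ and $\dot\xi$ give $|D(t,1)-D(0,1)|\lesssim\se$. Using \eqref{mean} again, we get $\lambda\le\ep^3$ on $[-2,2]$. Thus $u$ has a successor.

The function $\dist(u,\Sigma)$ differs from $\dist(p+w,\Sigma)$ by at most $|Q_g-p|$, whose mean over $B(\xi,r)$ is $O(\lambda/r)$. The gradient of $\dist(p+w,\Sigma)$ is $O(\se)$ in $L^2$. By Poincar\'e's inequality,
\begin{equation}\label{Dscale}
|D(t,r)-D(t,1)|\lesssim\se\log(2/r)+\lambda/r\ ,\qquad\lambda\le r\le1\ .
\end{equation}
Passing to the tilted slice in Lemma~\ref{restart} changes such a mean by $O(\se+\lambda/r)$, by the bound on $u_t$. Hence
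\[
D^+(0,1)\geq D(0,1)-C\se\log\tfrac1\ep\ .
\]

Now start from a map as in the proposition, and let $\ep_j=\ep^{(1+c/2)^j}$. For small $\ep_0$,
\[
C\sum_{j\geq0}\sqrt{\ep_j}\log\frac1{\ep_j}\le\frac14\ep^{1/3}\ .
\]
So we can form successors indefinitely, always keeping $D(0,1)\geq\frac14\ep^{1/3}\geq\frac14\ep_j^{1/3}$. This contradicts \eqref{succ}, because the scale of the first map has a positive minimum.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

By time reversal it suffices to show that the solution cannot exist on $[0,T]$. Suppose that it does. Smooth data which are constant for large $|x|$ are dense in the energy space \cite{ScU}. The conditions \eqref{near} and \eqref{far} are open, and so is existence on $[0,T]$. We may therefore assume that $\Phi$ is an $\ep$-bubble on $[0,T]$, with $\lambda(0)\approx1$ and $|\xi(0)|\le1$.

By \eqref{mean} and \eqref{far} we have $T\geq\ep^{-10}$. Rescale $[0,T]$ to $[-2,2]$. As in \eqref{Dscale}, the quantity $D(0,1)$ differs from the mean in \eqref{far} by $O(\se)$. This contradicts Proposition~\ref{none}.\qed

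\subsection{Proof of Theorem~\ref{local}}

Suppose that the solution exists for all positive times. After a translation and a rescaling we obtain an $\ep_0$-bubble $u$ on $[1,\infty)$ which equals $y_0$ for $|x|\geq t$. Its flux through the cone $|x|=t$ vanishes. Let $\rho=\sqrt{t^2-|x|^2}$ and $X_0=\rho^{-1}(t\partial_t+x\cdot\nabla)$. The Morawetz estimate \cite[Lemma 3.3]{ST2} gives
\[
\iint_{|x|\le t-1}\rho^{-1}|X_0u|^2\,dxdt\lesssim\E[u]\ .
\]
Put $u_n(t,x)=u(nt,nx)$. Then $X_0u_n\to0$ in $L^2_{loc}$ inside the cone. A subsequence converges weakly to a finite energy map $\Psi$. In dimension $2+1$, weak limits of smooth wave maps of bounded energy are weak wave maps \cite{FMS}. Thus $\Psi$ is a finite energy self-similar wave map in the cone, and is constant there by \cite[Theorem 4.1]{ST2}. Since $\Psi\in H^1_{loc}$ equals $y_0$ outside the cone, $\Psi\equiv y_0$.

It follows that $u_n(t)\to y_0$ in $L^2_{loc}$, uniformly for $t\in[1,5]$. The centers and scales of the $u_n$ are bounded on this interval. Since the limit is constant, the scales tend to zero uniformly.

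Let $\ep_k=\ep_0^{(1+c/2)^k}$, and fix $k\geq1$ with $\ep_k^{1/3}<\dist(y_0,\Sigma)$. Shift $[1,5]$ to $[-2,2]$. For large $n$ the scale of $u_n$ is so small that we can form $k$ successors. The last one is an $\ep_k$-bubble with $\lambda(0)\le1$. On $[-2,2]\times B(\xi(0),2)$ it is the composition of $u_n$ with an affine map from a compact family which does not depend on $n$. Hence its value of $D(0,1)$ tends to $\dist(y_0,\Sigma)$ as $n\to\infty$. This contradicts Proposition~\ref{none}.\qed

\subsection{Proof of the corollaries}

If $\dim\M\geq3$ then $\Sigma\neq\M$. Take $\ep_0$ so small that some $y_1\in\M$ has $\dist(y_1,\Sigma)>2\ep_0^{1/3}$. The data in $\U$ which satisfy \eqref{far}, with $\ep=\ep_0$ and some $T$, form an open set. They blow up by Theorem~\ref{main}.

To see that this set is dense, take smooth data in $\U$ which equal $(y_0,0)$ for large $|x|$. Let $\Gamma:\R\to\M$ be smooth, equal to $y_0$ on $(-\infty,0]$ and to $y_1$ on $[1,\infty)$. For $|x|\geq R$ replace $\Phi_0$ by $\Gamma(\log(|x|/R)/\log R)$. The change tends to zero in $H^1(\Sp)$ as $R\to\infty$, and \eqref{far} holds for large $T$. This proves Corollary~\ref{dense}.

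For Corollary~\ref{targets} it suffices to find a strictly stable $Q$. We first note that a conformal minimal immersion of $\Sp$ is strictly stable in our sense if the Hessian of area is positive definite on normal fields. Indeed, energy is at least area, with equality at $Q$. So the Hessian of the energy is nonnegative, and its null vectors are tangential. On a tangential field $dQ(X)$ it is a positive multiple of $\int|\bar\partial X|^2$.

If $\pi_2(\M)\neq0$, there is a harmonic sphere of least energy and area among all noncontractible maps \cite{SU}, \cite{MY}. In dimension three it is an immersion \cite{MY}. For a generic metric no closed immersed minimal submanifold has a nontrivial normal Jacobi field \cite{Wh}. This gives A).

In case B), the minimizer is a branched cover of a prime minimal sphere or projective plane \cite{GOR}. A projective plane is excluded, since the map would then be null-homologous, and so contractible by the Hurewicz theorem. A multiple cover is excluded by minimality. For a generic metric in dimension at least four, prime minimal spheres have no branch points, and their Jacobi fields are the six conformal ones \cite{Mo}. This gives B).

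For C), embed $\Sp\times D^{\dim\M-2}$ in a coordinate chart, and give it the metric $(1+|z|^2)g_{\Sp}+|dz|^2$. The sphere $z=0$ is minimal, with positive definite Hessian of area. By the implicit function theorem such a sphere exists for all nearby metrics.\qed

\end{document}
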